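\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\len}{\mathsf{len}}
\newcommand{\capa}{\mathsf{cap}}
\newcommand{\dem}{\mathsf{dem}}
\newcommand{\layer}{\mathsf{layer}}

\title{Nearly optimal directed multicut gaps\\ in minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kawarabayashi and Sidiropoulos \cite{KS21} proved that in a planar digraph on $n$ vertices, the minimum multicut exceeds the maximum multi-commodity flow by a factor of $O(\log^2 n)$.
We improve this to $O(\log n\log\log n)$, and we extend the bound to digraphs excluding any fixed minor.

We also show that the gap can be $\Omega(\log n/\log\log n)$, already for planar acyclic digraphs of treewidth three.
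Our bound is therefore optimal up to a factor of $O((\log\log n)^2)$, and the directed analogues of the Klein--Plotkin--Rao theorem and of the Gupta--Newman--Rabinovich--Sinclair conjecture are false.

The upper bound is algorithmic.
On minor-free digraphs it gives approximation ratios of $O(\log n\log\log n)$ for Directed Multicut, and $O(\log^2 n\log\log n)$ for Directed Sparsest Cut.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The ratio between cuts and multi-commodity flows governs the performance of many approximation algorithms.
In undirected graphs this ratio improves when the topology of the graph is restricted.
By the work of Klein, Plotkin, and Rao \cite{KPR93} (see also \cite{TV93}), excluding a fixed minor keeps the minimum multicut within a constant factor of the maximum flow.
Gupta, Newman, Rabinovich, and Sinclair \cite{GNRS} conjectured the same for sparsest cuts and concurrent flows.
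Proofs for planar graphs and for graphs of bounded treewidth were recently announced \cite{OAI26}.

Much less is known about digraphs.
In general the gaps are polynomial in the number of vertices \cite{CK09}.
To study restricted families, M\'emoli, Sidiropoulos, and Sridhar \cite{MSS18} introduced a directed counterpart of random partitions, which we phrase in terms of arcs.
Let $G$ be a digraph with non-negative arc lengths, and let $\Delta>0$.
A random set of arcs $S$ is a \emph{$(\beta,\Delta)$-quasipartition} of $G$ if
\begin{description}
\item{(i)} whenever $u$ can reach $v$ in $G-S$, we have $d_G(u,v)\leq\Delta$, and
\item{(ii)} every arc $e$ satisfies $\Pr[e\in S]\leq\beta\cdot\len(e)/\Delta$.
\end{description}
If such sets exist for all lengths, then the multicut gap of $G$ is $O(\beta)$.

One can take $\beta=O(t\log n)$ for digraphs of treewidth $t$ \cite{MSS18}.
Salmasi, Sidiropoulos, and Sridhar \cite{SSS19} obtained $\beta=O(1)$ for series-parallel digraphs, and for digraphs of bounded pathwidth.
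For planar digraphs, the best bound we are aware of is $\beta=O(\log^2 n)$, due to Kawarabayashi and Sidiropoulos \cite{KS21}.
These works leave open the order of the gap in minor-closed families.
They do not rule out a constant, and they give no polylogarithmic bound for an arbitrary excluded minor.
We show that the answer is $(\log n)^{1+o(1)}$, for every proper minor-closed family that contains the planar graphs of treewidth three.

\begin{theorem}[Quasipartitions of minor-free digraphs]\label{thm:main}
For every $\Delta>0$, every $K_r$-minor-free digraph on $n$ vertices admits a $(\beta,\Delta)$-quasipartition with
\[
\beta=O_r(\log n\log\log n).
\]
For digraphs of Euler genus $g$ one can take $\beta=O((g+\log n)\log\log n)$.
The quasipartition can be sampled in polynomial time, for fixed $r$ in the first case, and given a drawing in the second.
\end{theorem}

The two gaps in the next statement are defined in Section \ref{sec:prelims}.

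\begin{theorem}[Lower bound]\label{thm:lower}
For every integer $m\geq 2$ there is an instance on a planar acyclic digraph of treewidth at most three, with $n\leq 4m^m$ vertices, whose multicut gap and concurrent gap are both at least $m/2=\Omega(\log n/\log\log n)$.
\end{theorem}

To our knowledge, no super-constant lower bound on either gap was known for a proper minor-closed family.

\subsection{Our techniques}

Our construction shares its use of cut graphs with the stochastic planarization of Sidiropoulos \cite{Sid10}, and resembles it in partitioning around paths.
There, the topology of a graph is confined to a \emph{cut graph} made of a few paths with a common end-point.
Each path serves as a \emph{trunk}: vertices are partitioned horizontally by their distance to the trunk, and vertically by their position along it.
A trunk is charged for cutting a pair only when it is the first to \emph{settle} that pair, as in \cite{FRT03}.
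The loss is then governed by the number of paths, and not by the number of vertices on them.

In our setting, the obstacle is that a vertex $v$ no longer has a well-defined position along a directed trunk.
The further $v$ is allowed to travel, the earlier it can enter the trunk, and the entry point can change with every small increase of the radius.
Rounding with a single random radius may thus cut a very short arc with probability close to one.

We compute a position by binary search, interleaving the two kinds of partitioning.
At each step, a vertex compares its distance to a prefix of the trunk against a random window.
If the distance is outside the window, then the vertex continues in one half of the trunk.
If it is inside, then the vertex is settled, and its search ends.
An arc is likely to be cut at some step only if its head is likely to be settled there, and a vertex is settled only once.
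As a result, the $\log n$ steps cost only $O(\log\log n)$ in total.
This is the main new ingredient of the upper bound.
The width of the window has a truncated exponential distribution, as do the radii in \cite{Bar96}; the analysis also resembles that of the sparse vector technique in differential privacy (see \cite{DR14}).

The recursion on separators made of short directed paths follows \cite{KS21}, and rests on the layering of Thorup \cite{Tho04}.
We do not, however, split the graph into layers.
Our paths may change direction arbitrarily often, and the layers serve only to show that each arc is close to $O(1)$ directed pieces of a path.
This allows us to recompute the layers after deleting apices, and so to handle every excluded minor.

The lower bound is a recursive construction in which $m$ copies of a gadget are in parallel for the commodities outside, and in series for one new commodity.

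\subsection{Applications}

\paragraph{Multicut}
Rounding the standard linear program with Theorem \ref{thm:main} gives the following.

\begin{corollary}\label{cor:multicut}
On $K_r$-minor-free digraphs the multicut gap is $O_r(\log n\log\log n)$.
For fixed $r$, Directed Multicut has a randomized polynomial-time approximation algorithm with this ratio.
\end{corollary}

\paragraph{Sparsest cut}
For concurrent flows we lose one more logarithm.
The bound of \cite{KS21} for planar digraphs was $O(\log^3 n)$.

\begin{corollary}\label{cor:sparsest}
On $K_r$-minor-free digraphs the concurrent gap is $O_r(\log^2 n\log\log n)$.
For fixed $r$, Directed Sparsest Cut has a randomized polynomial-time approximation algorithm with this ratio.
\end{corollary}

We do not know whether the extra logarithm is necessary.

\paragraph{Feedback arc sets}
A small change to the lower bound shows that even the task of breaking all directed cycles incurs an unbounded gap.

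\begin{corollary}\label{cor:fas}
There are capacitated digraphs of treewidth at most four in which the minimum capacity of a feedback arc set exceeds the maximum fractional packing of directed cycles by a factor of $\Omega(\log n/\log\log n)$.
\end{corollary}

\subsection{Preliminaries}\label{sec:prelims}

All graphs are finite, and we assume $n\geq 4$.
A digraph $G$ comes with a function $\len:E(G)\to[0,\infty)$.
We write $d_G(u,v)$ for the length of a shortest directed path from $u$ to $v$, which is $\infty$ if there is none.
Distances to and from sets are defined by taking minima.

\paragraph{Topology}
Minors, genus, treewidth, connected components, and spanning trees of a digraph all refer to its underlying simple undirected graph.
For graphs on surfaces we follow \cite{MT01}.
In a rooted tree, the \emph{root path} of $v$ is the path between $v$ and the root; we identify it with its vertex set.
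We use two standard facts on tree decompositions.
Every clique is contained in a bag, and there is a bag whose removal leaves only components with at most half of the vertices.
The \emph{torso} of a bag $B$ is obtained from the subgraph induced on $B$ by turning the intersection of $B$ with each adjacent bag into a clique.

\paragraph{Flows and cuts}
An \emph{instance} consists of a digraph with positive arc capacities $\capa(e)$, and pairs $(s_i,t_i)$ of distinct vertices with positive demands $\dem_i$, where $s_i$ can reach $t_i$.
A set of arcs $S$ \emph{separates} the $i$-th pair if $s_i$ cannot reach $t_i$ in $G-S$.
Let $\dem(S)$ be the total demand of the pairs that $S$ separates.

A \emph{multicut} is a set that separates all pairs.
The \emph{multicut gap} is the minimum capacity of a multicut, divided by the maximum total flow that can be routed simultaneously between the pairs.
The (non-bipartite) Directed Sparsest Cut problem asks for a set $S$ minimizing $\capa(S)/\dem(S)$.
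The \emph{concurrent gap} is this minimum, divided by the largest $\theta$ such that $\theta\cdot\dem_i$ units can be routed from $s_i$ to $t_i$ for all $i$ simultaneously.

\subsection{Organization}
Section \ref{sec:cut} finds cut graphs and separators among the root paths of an arbitrary spanning tree.
Section \ref{sec:trunk} gives the random partition around a short directed path.
In Section \ref{sec:tree} we extend it to the root paths of a suitable tree, and in Section \ref{sec:quasi} we deduce the upper bounds.
Section \ref{sec:lower} contains the lower bounds.

\section{Cut graphs and separators}
\label{sec:cut}

The graphs in this section are undirected.
The first lemma is the tree--cotree argument of Eppstein \cite{Epp03} (see also \cite{EW05,DMW17}).
It is often stated for shortest-path trees, so we include a proof for arbitrary ones.

\begin{lemma}[Cut graph]\label{lem:surface}
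Let $J$ be a connected graph of Euler genus at most $g$, and let $T$ be a rooted spanning tree of $J$.
\begin{description}
\item{(i)} There is a union $Y$ of at most $2g$ root paths such that $J-Y$ is planar.
\item{(ii)} $J$ has a tree decomposition in which every bag is a union of at most $2g+3$ root paths.
\end{description}
\end{lemma}
\begin{proof}
We may assume that $J$ has at least three vertices and, decreasing $g$ if necessary, that it is cellularly embedded in a surface of Euler genus $g$.
Triangulate all faces, allowing loops and parallel edges.
The edges outside $T$ form a connected spanning subgraph of the dual; let $T^*$ be a spanning tree of this subgraph.
By Euler's formula, exactly $g$ edges are neither in $T$ nor dual to an edge of $T^*$.
Call them \emph{extra}, and let $Y$ be the union of the root paths of their end-points.

The complement of $T$ and the extra edges is an open disk, since it consists of the faces glued along $T^*$.
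If $g>0$, it remains an open disk as we repeatedly prune the leaves of $T$ that are not in $Y$.
The final disk contains the drawing of $J-Y$, which gives (i).

For (ii), let the bag of a face be the union of $Y$ and the root paths of its corners.
Every edge lies in a bag, and the vertices of $Y$ lie in all bags.
Let $x\notin Y$, and let $T_x$ be the subtree of $T$ rooted at $x$.
The bags containing $x$ are those of the faces incident with $T_x$.
A closed curve running closely around $T_x$ visits exactly these faces.
It crosses no extra edge, because $x\notin Y$.
It crosses $T$ at most once, at the edge joining $x$ to its parent.
Hence these faces induce a connected subgraph of $T^*$.
\end{proof}

For general excluded minors we use the structure theorem of Robertson and Seymour.

\begin{theorem}[\cite{RS03}, \cite{DHK05}]\label{thm:RS}
For every $r$ there is $h$ such that every $K_r$-minor-free graph has a tree decomposition in which each torso $J$ has the following form.
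For some set $A$ of at most $h$ vertices and some $p\leq h$, we have $J-A=J_0\cup J_1\cup\dots\cup J_p$, where:
\begin{description}
\item{(i)} $J_0$ is drawn on a surface of Euler genus at most $h$, and the \emph{vortices} $J_1,\ldots,J_p$ are pairwise vertex-disjoint.
\item{(ii)} There are disjoint closed disks on the surface, one per vortex, such that the disk of $J_i$ meets $J_0$ exactly in the vertices of $V(J_0)\cap V(J_i)$, and these lie on its boundary.
\item{(iii)} If $w_1,\ldots,w_t$ are these \emph{boundary vertices} in order, then $J_i$ has a path decomposition $(W_1,\ldots,W_t)$ with $w_j\in W_j$ and $|W_j|\leq h+1$ for all $j$.
\end{description}
For fixed $r$, this structure can be computed in polynomial time.
\end{theorem}

The next lemma is a variant of the path separator theorem of Abraham and Gavoille \cite{AG06}, with vortices treated as in \cite{DMW17}.
The point is that the tree is arbitrary, and may be chosen after the set $A$.

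\begin{lemma}[Separator]\label{lem:separator}
For every $r$ there is $k$ such that every $K_r$-minor-free graph $H$ on $\nu$ vertices has a set $A$ of at most $k$ vertices with the following property.
If $H-A$ has a component $K$ with more than $\nu/2$ vertices, then there is $z\in V(K)$ such that every spanning tree $T$ of $K$ rooted at $z$ has at most $k$ root paths whose removal from $K$ leaves only components with at most $\nu/2$ vertices.
\end{lemma}
\begin{proof}
In the decomposition of Theorem \ref{thm:RS}, take a bag $B$ such that every component of $H-B$ has at most $\nu/2$ vertices.
Let $J$ be its torso, with $A$ and $J_0,\ldots,J_p$ as in the theorem.
The neighborhood of each component of $H-B$ is a clique of $J$.
Suppose that $K$ exists.
Then $B'=B\cap V(K)$ is non-empty, and we pick any $z\in B'$.
Let $T$ be a spanning tree of $K$ rooted at $z$.
For $v\in B'\setminus\{z\}$, let $\pi(v)$ be the nearest proper ancestor of $v$ that lies in $B'$.
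The part of $T$ strictly between $v$ and $\pi(v)$ is empty or lies in one component of $H-B$.
Thus $v$ and $\pi(v)$ are adjacent in $J-A$.

We build a graph $J^+$ with a spanning tree $T^+$.
Start with $J_0$, and delete the vertices that are neither boundary vertices nor in $B'$.
In the disk of each vortex draw the path $w_1\ldots w_t$, together with a new vertex adjacent to all of $w_1,\ldots,w_t$.
This new vertex is their parent in $T^+$.
Every remaining non-boundary vertex $v\neq z$ of $J_0$ gets the parent $\pi(v)$; the edge between them is in $J_0$, since $v$ lies in no vortex.
At most $h+1$ vertices are left without a parent, and we join them to a new root.
The resulting graph $J^+$ has Euler genus at most $h+2(h+1)$.
Each root path of $T^+$ consists of new vertices, at most one boundary vertex, and a subset of one root path of $T$.

By Lemma \ref{lem:surface}, $J^+$ has a tree decomposition whose bags are unions of at most $6h+7$ root paths of $T^+$.
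For each boundary vertex $w_j$, add $W_j$ to every bag that originally contained $w_j$.
For a vertex $v$ of a vortex, the vertices $w_j$ with $v\in W_j$ form a path in $J^+$, so the bags that now contain $v$ form a subtree.
Intersecting all bags with $B'$, we obtain a tree decomposition of $J[B']$.
Since each vertex lies on its own root path, every bag is covered by at most $k=(6h+7)(h+2)$ root paths of $T$.

Assign each vertex of $B'$ to a node whose bag contains it.
For each component $C$ of $K-B'$, assign all vertices of $C$ to one node whose bag contains the clique $N_K(C)$.
Choose a node such that every branch of the decomposition tree at that node is assigned at most $\nu/2$ vertices, and let $X$ be its bag.
A component of $K-X$ that meets $B'$ has all its vertices assigned to one branch.
A component that misses $B'$ is a component of $H-B$.
In both cases it has at most $\nu/2$ vertices, so the root paths covering $X$ are as required.
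\end{proof}

\section{Partitioning around a directed trunk}
\label{sec:trunk}

Let $H$ be a digraph on at most $n$ vertices, and let $Q=q_1q_2\ldots q_N$ be a directed path in $H$, which we call the trunk.
For $i\in\{1,\ldots,N\}$ and $v\in V(H)$, let
\[
f_i(v)=d_H(v,\{q_1,\ldots,q_i\}).
\]
We define a random \emph{position} $\lambda(v)\in\{1,\ldots,N+1\}$ for every vertex $v$.

Set $D=\lceil\log_2(n+1)\rceil$ and $\kappa=2\ln(D+1)$, so that $\kappa=O(\log\log n)$.
Pick $\rho_1,\ldots,\rho_D\in[0,1/2)$ independently, each with density
\[
\frac{\kappa e^{-\kappa\rho}}{Z},\qquad\mbox{where } Z=1-e^{-\kappa/2}=\frac{D}{D+1}.
\]
All vertices use the same $\rho_1,\ldots,\rho_D$.

Each vertex $v$ maintains an interval of integers $[a,b]$, initially $[1,N+1]$.
If $a=b$, then its search ends with $\lambda(v)=a$.
Otherwise it performs another step.
In step $j$ it computes $i=\lfloor(a+b)/2\rfloor\leq N$, and proceeds as follows.

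\begin{description}
\item{\textbf{Horizontal test:}}
If $|f_i(v)-1/2|\leq\rho_j$, then $v$ is \emph{settled}, and its search ends with $\lambda(v)=i$.

\item{\textbf{Vertical move:}}
If $f_i(v)<1/2-\rho_j$, then $v$ moves \emph{left}, to the interval $[a,i]$.
If $f_i(v)>1/2+\rho_j$, then $v$ moves \emph{right}, to the interval $[i+1,b]$.
\end{description}

Every move halves the number of integers in the interval, up to rounding, so there are at most $D$ steps.

\begin{lemma}\label{lem:position}
We always have $\lambda(q_t)\leq t$ for all $t$.
Moreover, if $\lambda(v)\leq N$, then $f_{\lambda(v)}(v)\leq 1$.
\end{lemma}
\begin{proof}
If $i\geq t$, then $f_i(q_t)=0<1/2-\rho_j$, and $q_t$ moves left.
Thus $q_t$ can be settled or move right only when $i<t$.
In particular its interval always has $a\leq t$, and the first claim follows.
For the second, a vertex $v$ settled at $i$ has $f_i(v)\leq 1/2+\rho_j<1$.
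If $v$ is never settled, then $\lambda(v)$ is the final value of $b$, and $b$ is changed to $i$ only when $f_i(v)<1/2$.
\end{proof}

\subsection{Bounding the probability of cutting an arc}

We will cut the arcs along which the position decreases.

\begin{lemma}\label{lem:prob}
For every arc $(x,y)$ of $H$, we have $\Pr[\lambda(x)>\lambda(y)]\leq 11\kappa\cdot\len(x,y)$.
\end{lemma}
\begin{proof}
Let $\ell=\len(x,y)$.
We may assume that $\ell\leq 1/\kappa$.
By the triangle inequality,
\begin{equation}
f_i(x)\leq f_i(y)+\ell\qquad\mbox{for all } i. \label{eq:triangle}
\end{equation}
Suppose that $y$ performs step $j$, with midpoint $i$, and let $\sigma_j=|f_i(y)-1/2|$.
Call this step \emph{critical} if $|\rho_j-\sigma_j|\leq\ell$.

We first show that if $\lambda(x)>\lambda(y)$, then some step is critical.
Consider the first step $j$ at which $x$ and $y$ have different outcomes.
They perform it with the same midpoint $i$.
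Moving left leads to a position at most $i$, being settled gives position $i$, and moving right leads to a position greater than $i$.
So one of the following holds.
\begin{itemize}
\item The vertex $y$ moves left and $x$ does not.
By (\ref{eq:triangle}), $f_i(y)<1/2-\rho_j\leq f_i(y)+\ell$.
\item The vertex $x$ moves right and $y$ does not.
By (\ref{eq:triangle}), $f_i(y)\leq 1/2+\rho_j<f_i(y)+\ell$.
\end{itemize}
Thus $f_i(y)-1/2$ is within $\ell$ of $-\rho_j$ or of $\rho_j$.
Taking absolute values, we see that step $j$ is critical.

Next, fix $j$ and condition on $\rho_1,\ldots,\rho_{j-1}$.
This determines whether $y$ performs step $j$, and if so, it determines $\sigma_j\in[0,\infty]$.
In that case $y$ is settled at step $j$ with conditional probability
\[
\Pr[\rho_j\geq\sigma_j]\;\geq\;\frac{e^{-\kappa\sigma_j}-e^{-\kappa/2}}{Z}\;=\;\frac{e^{-\kappa\sigma_j}}{Z}-\frac1D.
\]
Since $\kappa\ell\leq 1$, the density of $\rho_j$ within distance $\ell$ of $\sigma_j$ is at most $e\kappa\cdot e^{-\kappa\sigma_j}/Z$.
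Hence
\[
\Pr[|\rho_j-\sigma_j|\leq\ell]\;\leq\;2e\kappa\ell\cdot\frac{e^{-\kappa\sigma_j}}{Z}\;\leq\;2e\kappa\ell\left(\Pr[\rho_j\geq\sigma_j]+\frac1D\right).
\]
We now remove the conditioning and sum over $j$.
Because $y$ is settled at most once, we get
\[
\Pr[\lambda(x)>\lambda(y)]\;\leq\;2e\kappa\ell\sum_{j=1}^D\left(\Pr[y\mbox{ is settled at step } j]+\frac1D\right)\;\leq\;4e\kappa\ell\;\leq\;11\kappa\ell.\qedhere
\]
\end{proof}

We say that a set of arcs $S$ \emph{secures} a set of vertices $X$ in $H$ if $d_H(u,v)\leq 4$ whenever $H-S$ contains a directed path from $u$ to $v$ that meets $X$.
The two lemmas give the main result of this section.

\begin{theorem}\label{thm:trunk}
Let $Q$ be a directed path of length at most $1$ in a digraph $H$ on at most $n$ vertices.
There is a random set of arcs $S_Q$ that always secures $V(Q)$ in $H$, such that every arc $(x,y)$ satisfies
\[
\Pr[(x,y)\in S_Q]\leq 22\kappa\cdot\len(x,y).
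\]
Moreover, $(x,y)$ can belong to $S_Q$ only if $d_H(y,V(Q))\leq 1$ or $d_H(V(Q),x)\leq 1$.
\end{theorem}
\begin{proof}
Let $S^{\rm in}$ be the set of arcs $(x,y)$ with $\lambda(x)>\lambda(y)$.
Such an arc has $\lambda(y)\leq N$, and so $d_H(y,V(Q))\leq 1$ by Lemma \ref{lem:position}.
Suppose that $u$ can reach $q_t$ in $H-S^{\rm in}$.
Then $\lambda(u)\leq\lambda(q_t)\leq t$.
By Lemma \ref{lem:position}, there is $i\leq t$ with $d_H(u,q_i)\leq 1$.
Continuing along $Q$, we get $d_H(u,q_t)\leq 2$.

Applying the same construction after reversing all arcs gives a set $S^{\rm out}$.
Its arcs $(x,y)$ have $d_H(V(Q),x)\leq 1$, and if $q_t$ can reach $v$ in $H-S^{\rm out}$, then $d_H(q_t,v)\leq 2$.
Thus $S_Q=S^{\rm in}\cup S^{\rm out}$ secures $V(Q)$.
The probability bound follows from Lemma \ref{lem:prob}.
\end{proof}

\section{Alternating trees}
\label{sec:tree}

The root paths of a spanning tree need not be short, or directed.
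We now choose a tree in which each of them can nevertheless be secured at the cost of $O(1)$ trunks.
The tree is the one underlying Thorup's layering \cite{Tho04}.

\begin{lemma}\label{lem:tree}
Let $H$ be a connected digraph on at most $n$ vertices in which all arcs have length at most $1$, and let $z\in V(H)$.
There is a spanning tree $T$ rooted at $z$ with the following property.
For every root path $P$ of $T$, there is a random set of arcs $S_P$ that always secures $P$ in $H$, such that $\Pr[e\in S_P]\leq 220\kappa\cdot\len(e)$ for every arc $e$.
\end{lemma}
\begin{proof}
Let $V_0=\{z\}$, and for $i\geq 1$ let
\[
V_i=\begin{cases}
\{v: d_H(V_{i-1},v)\leq 1\} & \mbox{if $i$ is odd,}\\
\{v: d_H(v,V_{i-1})\leq 1\} & \mbox{if $i$ is even.}
\end{cases}
\]
These sets are nested.
If $d_H(u,v)\leq 1$ and one of $u,v$ is in $V_i$, then the other is in $V_{i+2}$.
Since $H$ is connected and its arcs have length at most $1$, every vertex $v$ lies in some $V_i$.
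Let $\layer(v)$ be the least such $i$.
We have
\begin{equation}
d_H(u,v)\leq 1\quad\Longrightarrow\quad|\layer(u)-\layer(v)|\leq 2. \label{eq:layers}
\end{equation}

For odd $i$, attach the vertices of $V_i\setminus V_{i-1}$ by a forest of shortest paths from $V_{i-1}$.
For even $i$, use a forest of shortest paths to $V_{i-1}$.
The union of these forests is the tree $T$.

Let $P$ be a root path.
Layers do not increase as we follow $P$ towards the root.
The vertices of $P$ in layer $i$, if there are any, therefore form a directed path $Q_i$ of length at most $1$.
Let $S_P$ be the union of the sets $S_{Q_i}$ given by Theorem \ref{thm:trunk}, each computed in the whole of $H$.
This set secures $P$.
By (\ref{eq:layers}), an arc $(x,y)$ can belong to $S_{Q_i}$ only if $i$ is within $2$ of $\layer(x)$ or of $\layer(y)$.
There are at most ten such values of $i$, and the bound follows.
\end{proof}

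\section{Quasipartitions}
\label{sec:quasi}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Scale the lengths so that $\Delta=4$.
Put all arcs of length greater than $1$ into $S$, which is allowed when $\beta\geq 4$.
Let $G'$ be the remaining digraph.
We run the following recursive procedure on each component of $G'$.

The input is a connected induced subgraph $H$ of $G'$, on $\nu$ vertices.
If $\nu=1$, we stop.
Otherwise, let $A$ be given by Lemma \ref{lem:separator}.
For each $a\in A$, apply Theorem \ref{thm:trunk} in $H$ to the one-vertex path $a$, and add the resulting arcs to $S$.
Suppose that $H-A$ has a component $K$ with more than $\nu/2$ vertices, and let $z$ be as in Lemma \ref{lem:separator}.
In that case, let $T$ be the tree given by Lemma \ref{lem:tree} for $K$ and $z$.
For each of the at most $k$ root paths $P$ given by Lemma \ref{lem:separator}, add to $S$ the set $S_P$, computed in $K$.
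Finally, delete $A$ and these root paths, if any, from $H$, and recurse on the components that remain.

Each of these components has at most $\nu/2$ vertices.
An arc $e$ of $G'$ therefore takes part in at most $\log_2 n$ calls.
Each call adds it to $S$ with probability at most $242k\kappa\cdot\len(e)$.
Hence
\[
\Pr[e\in S]\leq 242k\kappa\log_2 n\cdot\len(e)=O_r(\log n\log\log n)\cdot\len(e).
\]

Now let $R$ be a directed path from $u$ to $v\neq u$ in $G-S$.
Consider the deepest call whose input $H$ contains $R$.
Since $R$ is connected, it contains a vertex deleted in that call.
If $R$ meets $A$, then $d_H(u,v)\leq 4$, because $S$ secures $A$ in $H$.
Otherwise $R$ lies in one component of $H-A$, and meets one of the chosen root paths.
This component is $K$, and $S$ secures that root path in $K$, so $d_K(u,v)\leq 4$.
In both cases $d_G(u,v)\leq 4$.

For planar digraphs, Lemma \ref{lem:surface}(ii) can replace Lemma \ref{lem:separator}, with $A=\emptyset$ and $k=3$.
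If $G$ has Euler genus $g$, we begin with one additional call on each component $H$ of $G'$.
It takes the tree of Lemma \ref{lem:tree}, secures in $H$ the at most $2g$ root paths of Lemma \ref{lem:surface}(i), and deletes them.
This adds $O(g\kappa)\cdot\len(e)$ to the probability of cutting $e$, and all later inputs are planar.

Given the structure of Theorem \ref{thm:RS}, or a drawing, every step takes polynomial time.
\end{proof}

In the next two proofs, $\beta$ is the parameter of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:multicut}]
By linear programming duality, we can compute lengths such that $d_G(s_i,t_i)\geq 1$ for all $i$, and $\sum_e\capa(e)\len(e)$ equals the maximum total flow.
A $(\beta,1/2)$-quasipartition is always a multicut, and its expected capacity is at most $2\beta$ times this sum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sparsest}]
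We use the standard reduction over scales.
Let $\theta$ be the value of the maximum concurrent flow.
By duality, we can compute lengths with
\[
\sum_e\capa(e)\len(e)=\theta\qquad\mbox{and}\qquad\sum_i\dem_i\cdot d_G(s_i,t_i)=1.
\]
For each pair at positive distance, let $j_i$ be the integer with $2^{j_i+1}<d_G(s_i,t_i)\leq 2^{j_i+2}$, and let $I$ be the set of these integers.
For $j\in I$, round all lengths smaller than $2^j/n$ down to zero, and let $S_j$ be a $(\beta,2^j)$-quasipartition for the rounded lengths.
Rounding decreases distances by at most $2^j$, so $S_{j_i}$ separates the $i$-th pair.
Thus we always have
\begin{equation}
\sum_{j\in I}2^j\,\dem(S_j)\geq 1/4. \label{eq:dem}
\end{equation}

Fix an arc $e$, and consider the sum $\sum_{j\in I}2^j\Pr[e\in S_j]$.
The terms with $2^j>n\cdot\len(e)$ vanish.
Those with $2^j\leq\len(e)$ add up to at most $2\,\len(e)$.
Each of the $O(\log n)$ remaining terms is at most $\beta\cdot\len(e)$.
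Therefore
\begin{equation}
\mathbb{E}\Big[\sum_{j\in I}2^j\,\capa(S_j)\Big]\leq O(\beta\log n)\cdot\theta. \label{eq:cap}
\end{equation}
By (\ref{eq:dem}) and (\ref{eq:cap}), the expectation of $\min_{j\in I}\capa(S_j)/\dem(S_j)$ is $O(\beta\log n)\cdot\theta$.
\end{proof}

\section{The lower bound}
\label{sec:lower}

Fix $m\geq 2$.
We consider words of length at most $m$ over $\{1,\ldots,m\}$, including the empty word, and write $wi$ for $w$ followed by the letter $i$.
The digraph $G$ has two vertices $a_w$ and $b_w$ for each word $w$, and hence at most $4m^m$ vertices.
It has two kinds of arcs.

\begin{description}
\item{\textbf{Lanes:}}
For every $w$ with $|w|=m$, there is an arc $(a_w,b_w)$ of capacity $1$.

\item{\textbf{Connectors:}}
For every $w$ with $|w|<m$, there are arcs $(a_w,a_{wi})$ and $(b_{wi},b_w)$ for $1\leq i\leq m$, and arcs $(b_{wi},a_{w(i+1)})$ for $1\leq i<m$.
They all have capacity $m^m$.
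\end{description}

Let $G_w$ be the subgraph induced on the vertices whose words have $w$ as a prefix.
It contains $m^{m-|w|}$ lanes.
For every $w$ with $|w|<m$, the instance has the pair $(a_{w1},b_{wm})$, with demand $m^{m-|w|}$.
The total demand is $m^{m+1}$.

\begin{lemma}\label{lem:shape}
The digraph $G$ is acyclic and planar, and has treewidth at most three.
\end{lemma}
\begin{proof}
Order $G_w$ recursively as $a_w,G_{w1},\ldots,G_{wm},b_w$.
All arcs go forward in this order.

We draw $G_w$ in a disk, with $a_w$ at the top and $b_w$ at the bottom.
To do so, place the disks of $G_{w1},\ldots,G_{wm}$ side by side, with $a_w$ above them and $b_w$ below them.
The arc $(b_{wi},a_{w(i+1)})$ is drawn in the gap between two consecutive disks.

Finally, we construct a tree decomposition of $G_w$ with a bag containing $a_w$ and $b_w$.
If $|w|=m$, one bag suffices.
Otherwise, arrange the bags $\{a_w,b_w,a_{wi},b_{wi}\}$ and $\{a_w,b_w,b_{wi},a_{w(i+1)}\}$ alternately in a path, in increasing order of $i$.
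Attach the decomposition of $G_{wi}$, at a bag containing $a_{wi}$ and $b_{wi}$, to the $i$-th bag of the first kind.
\end{proof}

\begin{lemma}\label{lem:flow}
Every directed path from $a_{w1}$ to $b_{wm}$ uses at least $m$ lanes.
\end{lemma}
\begin{proof}
By the order above, the path stays in $G_{w1},\ldots,G_{wm}$.
The only arcs between these subgraphs are the arcs $(b_{wi},a_{w(i+1)})$.
So the path traverses every $G_{wi}$ from $a_{wi}$ to $b_{wi}$.
Each traversal uses a lane, since no connector leads from an $a$-vertex to a $b$-vertex.
\end{proof}

\begin{lemma}\label{lem:cut}
Every set of arcs $S$ satisfies $\dem(S)\leq 2m\cdot\capa(S)$.
\end{lemma}
\begin{proof}
If $S$ contains a connector, then $\dem(S)\leq m^{m+1}\leq m\cdot\capa(S)$.
So suppose that $S$ consists of lanes.
Call a word $w$ \emph{full} if $S$ contains all lanes of $G_w$.
If $w$ is not full, then $a_w$ can reach $b_w$ through a surviving lane.
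Hence, if $S$ separates the pair of $w$, then some $wi$ is full.
We bound the demand of these pairs in two parts.

If $w$ is itself full, then its demand is the number of lanes of $G_w$, all of which are in $S$.
Each lane lies in $G_w$ for exactly $m$ words with $|w|<m$.
These pairs therefore have total demand at most $m|S|$.

If $w$ is not full, choose a full word $wi$.
No proper prefix of $wi$ is full, so the subgraphs $G_{wi}$ chosen for different words $w$ are disjoint.
The demand of $w$ is $m$ times the number of lanes of $G_{wi}$.
These pairs also have total demand at most $m|S|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The lanes have total capacity $m^m$.
By Lemma \ref{lem:flow}, the total flow is at most $m^{m-1}$, and so the value of any concurrent flow is at most $m^{m-1}/m^{m+1}=1/m^2$.
By Lemma \ref{lem:cut}, every multicut has capacity at least $m^m/2$, and every set $S$ with $\dem(S)>0$ has $\capa(S)/\dem(S)\geq 1/(2m)$.
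Both gaps are thus at least $m/2$.
Lemma \ref{lem:shape} gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fas}]
For every $w$ with $|w|<m$, add a \emph{return arc} $(b_{wm},a_{w1})$ of capacity $m^m$.
Adding $a_{w1}$ to each bag on the path of bags built for $w$ shows that the treewidth is at most four.
A feedback arc set either contains a return arc or is a multicut of $G$, so it has capacity at least $m^m/2$.

Every directed cycle uses a return arc.
Choose one whose word $w$ is shortest.
In the order of Lemma \ref{lem:shape}, the subgraphs $G_{w1},\ldots,G_{wm}$ form an interval.
The only arcs that go backward across either end of this interval are return arcs of proper prefixes of $w$, and the cycle uses none of them.
So the cycle stays in the interval.
As in Lemma \ref{lem:flow}, it traverses every $G_{wi}$ from $a_{wi}$ to $b_{wi}$, and uses at least $m$ lanes.
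Every fractional packing of directed cycles therefore has value at most $m^{m-1}$.
\end{proof}

\end{document}
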